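\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremz}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\toto}{\rightrightarrows}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\renewcommand{\d}{{\rm d}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Poisson structures and Lie algebroids around compact leaves}
\author{Claude}
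\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Weinstein's splitting theorem that holds around a whole leaf. Near a compact symplectic leaf with finite fundamental group, every smooth Poisson structure is the minimal coupling of its transverse Poisson structure with a principal bundle whose structure group is compact. Nothing is assumed about the transverse structure, the isotropy Lie algebra, integrability or second cohomology. There is a parallel theorem for Lie algebroids. The normal forms of Conn, Monnier--Zung and Crainic--M\u arcu\c t follow as special cases. The proof resembles the metric approach to linearization of del Hoyo and Fernandes, with an elliptic equation in the role of the geodesic equation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Weinstein's splitting theorem \cite{wein} describes a Poisson manifold, near a point, as the product of the symplectic leaf and a transverse Poisson structure. The normal form problem around a leaf $L$ asks how the copies of the transverse structure fit together along $L$. Vorobjev \cite{vor1} encoded this in a nonlinear connection, whose holonomy lies a priori in an infinite-dimensional group of germs. To our knowledge, general smooth normal forms with a finite-dimensional structure group are available only when $L$ is a point \cite{conn,mz} or when the isotropy Lie algebra is compact \cite{cm,marcut,vor2}. For arbitrary isotropy, the closest results are the Levi--Malcev theorem of \cite{lgr} and the classification of \cite{flg}, in the setting of singular foliations. Both are formal, and \cite{flg} expresses the expectation that compactness assumptions should allow one to go beyond infinite jets. Here we solve the smooth problem, for Poisson structures and for Lie algebroids, around every compact leaf with finite fundamental group.

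\smallskip

Our argument resembles the proof of the linearization theorem for proper groupoids by del Hoyo and Fernandes \cite{dhf}. They pass to a principal bundle on which the groupoid becomes elementary, choose an invariant metric there, and descend. This is their \emph{gauge trick}. The linearizing map is then obtained from the metric by solving an equation with unique solutions, the geodesic equation, and so it respects all the structure that the metric respects. We work in a situation where there may be no groupoid and no linearization. For a leaf $L$ of a Lie algebroid $A\to M$ there are three steps:
\begin{enumerate}[(i)]
\item We find a compact group $K$, a principal $K$-bundle $P\to L$ with $P$ simply connected and $H^2(P;\R)=0$, and a $K$-invariant morphism $\iota:TP\to A|_L$. We call $(P,\iota)$ a \textbf{frame}. It maps the algebroid of the compact gauge groupoid $(P\times P)/K$ to $A$, in general neither injectively nor surjectively.
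\item We choose a $K$-invariant metric on $P$. For each small vector $v$ normal to $L$, the metric singles out one morphism $\Phi_v:TP\to A$ that deforms $\iota$ in the direction $v$.
\item By uniqueness the family $\Phi_v$ is $K$-invariant, so it descends to the normal bundle $\nu(L)$. The resulting map is our exponential map.
\end{enumerate}
The outcome is a smooth Levi decomposition along the leaf.

\begin{theoremz}\label{thmz:1}
Let $L$ be a compact leaf of a Lie algebroid $A$, with $\pi_1(L)$ finite. Then $L$ admits a frame. Every frame extends to a morphism from the linear action algebroid $(TP/K)\ltimes\nu(L)$ to $A$, defined near $L$ and covering a tubular neighborhood. On this neighborhood $A$ is the algebroid associated with $P$ and an inner action of $K$ on the transverse algebroid.
\end{theoremz}

The main application is to Poisson geometry. Suppose that $K$ acts on a Poisson manifold $W$ with moment map $\mu$, that $\theta$ is a connection on $P$, and that $\omega$ is a symplectic form on $L$. The closed form $\omega+\d\<\mu,\theta\>$ then defines the \textbf{minimal coupling} on $P\times_KW$, which we recall in Section \ref{sub:coupling}.

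\begin{theoremz}\label{thmz:2}
Let $L$ be a compact symplectic leaf of a smooth Poisson manifold, with $\pi_1(L)$ finite. There are a compact Lie group $K$, a principal $K$-bundle $P\to L$, and a linear Hamiltonian action of $K$ on the transverse Poisson structure $(W,\pi_W)$, such that a neighborhood of $L$ is Poisson diffeomorphic to a neighborhood of $L$ in the minimal coupling $P\times_KW$.
\end{theoremz}

One may take for $P$ the bundle of any frame. Particular choices give back:
\begin{itemize}
\item Conn's linearization theorem \cite{conn}, when $L$ is a point with compact semisimple isotropy;
\item the smooth Levi decomposition of Monnier and Zung \cite{mz}, when $L$ is a point and $\kk$ is a compact semisimple subalgebra of the isotropy;
\item the normal form of Crainic and M\u arcu\c t \cite{cm}, when the Poisson homotopy bundle of $L$ is smooth, compact and has $H^2=0$.
\end{itemize}
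Once the frame is fixed, the normal form is unique. The classification of Poisson structures around $L$ thus reduces to an equivariant problem at one point.

\begin{theoremz}\label{thmz:3}
Let $(L,\omega)$ be a compact symplectic manifold and $P\to L$ a principal $K$-bundle, with $K$ compact, $P$ simply connected and $H^2(P;\R)=0$. Minimal coupling induces a bijection between the isomorphism classes of:
\begin{enumerate}[(a)]
\item germs of Hamiltonian $K$-spaces $(W,\pi_W,\mu)$ at a fixed point where $\pi_W$ and $\mu$ vanish;
\item germs of Poisson manifolds $M$ along a symplectic leaf $(L,\omega)$, together with a frame $\iota:TP\to T^*M|_L$.
\end{enumerate}
In (b), isomorphisms are required to fix $L$ pointwise and to preserve the frames.
\end{theoremz}

In comparison with the earlier normal forms, (i) the transverse structure is arbitrary, (ii) the algebroid over the leaf need not be integrable, (iii) there is no condition on second cohomology, because we can always arrange it by enlarging $K$, and (iv) the analysis reduces to Hodge theory on $P$ and the inverse function theorem in Banach spaces.

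Several ingredients are borrowed. Step (ii) above uses Kuranishi's method \cite{kur}, which \v Severa and \v Sira\v n \cite{ss} applied to morphisms defined on simplices. Elliptic theory on a compact leaf is used in \cite{cf1}, and the role of the condition $H^2=0$ is made clear in \cite{cf2,cm}. Casimir-valued cohomology classes appear as obstructions to linearization in \cite{vor2}, and in our normal form they become components of the moment map. The use of Dirac pullbacks and gauge transformations follows \cite{am,blm}.

\section{Frames of a leaf}

A leaf of a Lie algebroid does not come with a compact groupoid. In this section we construct one. Everything is of class $C^\infty$, leaves are connected, and so are simply connected spaces. Groups act on the left, and $\zeta_N$ denotes the vector field on $N$ with flow $\exp(t\zeta)$.

\subsection{Background on Lie algebroids}

Let $A\to M$ be a Lie algebroid with anchor $\rho$, and let $\Omega(A)=\Gamma(\wedge A^*)$ be its differential graded algebra of forms. A {\bf morphism} is a bundle map whose pullback on forms commutes with the differentials. For a map $f:N\to M$ transverse to the anchor, $f^!A=TN\times_{TM}A$ is the {\bf pullback algebroid}. If $f$ is the inclusion of a slice complementary to a leaf, this is the {\bf transverse algebroid}.

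The restriction $A_L$ to a leaf $L$ is transitive, and its isotropy $\g_L=\ker\rho|_L$ is a locally trivial bundle of Lie algebras. The algebroid $A_L$ is represented on $\g_L$ by the bracket. It is represented on the normal bundle $\nu(L)$ by the Bott connection, which is induced by $X\mapsto[\rho(a),X]$.

\begin{definition}
Let $L$ be a compact leaf. A {\bf frame} of $L$ consists of a compact Lie group $K$, a principal $K$-bundle $p:P\to L$ with $P$ simply connected and $H^2(P;\R)=0$, and a $K$-invariant morphism $\iota:TP\to A_L$ covering $p$.
\end{definition}

Equivalently, $\iota$ is a morphism $TP/K\to A_L$ over the identity. The homotopy sequence gives $\pi_1(L)\cong\pi_0(K)$, so a frame can exist only if $\pi_1(L)$ is finite.

\begin{example}\label{ex:point}
Let $L$ be a point and $\kk$ a compact semisimple subalgebra of its isotropy algebra. The simply connected group $P=K$, with its Maurer--Cartan form, is a frame.
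\end{example}

\begin{example}
Let $A_L=TL\oplus\R$ be the extension of $TL$, for $L=S^2\times S^2$, defined by $\omega_1+\sqrt2\,\omega_2$, where $\omega_i$ are the two area forms. This algebroid is not integrable. It nevertheless has a frame with $P=S^3\times S^3$ and $K=S^1\times S^1$, because the form has an invariant primitive on $P$. The induced map $\kk\to\R$ has a kernel of irrational slope.
\end{example}

\subsection{Existence of frames}

\begin{theorem}\label{thm:frames}
Every compact leaf $L$ with finite fundamental group admits a frame. The image of $\iota$ can be required to contain a given compact semisimple subalgebra $\mathfrak s$ of the isotropy algebra at a point $z\in L$.
\end{theorem}

\begin{proof}
Let $Z\subset\g_L$ be the bundle of centers. It is the kernel of the representation of $A_L$ on $\g_L$. Hence $A_L/Z$ is a subalgebroid of $\mathfrak{gl}(\g_L)$, and so it is integrable \cite{mm}. Taking a source fiber of its source simply connected integration, we get $A_L/Z=TQ/\Gamma$ for a principal $\Gamma$-bundle $Q\to L$ with $Q$ simply connected. The group $\pi_0(\Gamma)\cong\pi_1(L)$ is finite. By the Cartan--Iwasawa--Malcev theorem \cite[Ch.~XV]{hoch}, every compact subgroup of $\Gamma$ lies in a compact subgroup $K_1$ such that $\Gamma/K_1$ is diffeomorphic to a Euclidean space. For such a $K_1$ the bundle $Q$ has a reduction $Q_1$ to $K_1$ through any given point, and $Q_1\subset Q$ is a homotopy equivalence. Thus $Q_1$ is compact and simply connected, and we have a morphism $TQ_1/K_1\to A_L/Z$.

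Next we kill the second cohomology. Let $\mathfrak t=H_2(Q_1;\R)$, let $\Lambda\subset\mathfrak t$ be the image of $H_2(Q_1;\Z)$, and let $T=\mathfrak t/\Lambda$. Each $k\in K_1$ induces an automorphism $k_*$ of $\mathfrak t$ and of $T$. Choose $K_1$-invariant metrics on $Q_1$ and on $\mathfrak t$. Let $R\in\Omega^2(Q_1;\mathfrak t)$ be the harmonic form whose integral over each cycle is the homology class of that cycle. By uniqueness, $k^*R=k_*\circ R$. The periods of $R$ lie in $\Lambda$, so $R$ is the curvature of a connection $\vartheta$ on a principal $T$-bundle $P\to Q_1$. The boundary map
$$\pi_2(Q_1)=H_2(Q_1;\Z)\to\pi_1(T)=\Lambda$$
is the projection, up to sign. So $P$ is simply connected and $\pi_2(P)$ is finite, and $H^2(P;\R)=0$ by the Hurewicz theorem.

Let $K$ be the group of diffeomorphisms $\tilde k$ of $P$ that cover some $k\in K_1$ and satisfy
$$\tilde k(\tau x)=k_*(\tau)\,\tilde k(x)\quad(\tau\in T),\qquad \tilde k^*\vartheta=k_*\circ\vartheta.$$
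Over a simply connected base, a torus bundle with connection is determined up to isomorphism by its curvature, and its automorphisms are the elements of the torus \cite{kostant}. So there is an exact sequence $1\to T\to K\to K_1\to1$. Give $P$ the metric obtained by adding $\<\vartheta,\vartheta\>$ to the pullback of the metric of $Q_1$. Then $K$ is a closed subgroup of the isometry group, hence a compact Lie group acting smoothly. By the exact sequence it acts freely and transitively on each fiber of $P\to L$. We obtain a morphism $TP/K\to A_L/Z$.

It remains to lift this morphism to $A_L$. The fibered product $(TP/K)\times_{A_L/Z}A_L$ is an extension of $TP/K$ with abelian kernel $Z$, and it splits if its class in $H^2(TP/K;Z)$ vanishes. This group is computed by the invariant forms on $P$ with values in the flat bundle $p^*Z$. That bundle is trivial because $P$ is simply connected. Since $H^2(P;\R)=0$ and primitives can be averaged over $K$, the group is zero. A splitting gives $\iota$.

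For the last assertion, use a point of $Q$ over $z$ to identify the Lie algebra of $\Gamma$ with $\g_z/Z_z$. The image of $\mathfrak s$ generates a compact subgroup. Choose $K_1$ containing it, and $Q_1$ through that point. The image $\mathfrak h\subset\g_z$ of the isotropy algebra of $TP/K$ is then a subalgebra with $\mathfrak s\subset\mathfrak h+Z_z$. Therefore $\mathfrak s=[\mathfrak s,\mathfrak s]\subset\mathfrak h$.
\end{proof}

\section{The exponential map of a frame}

We fix a Lie algebroid $A\to M$, a compact leaf $L$ and a frame $(P,\iota)$. We also fix a $K$-invariant metric on $P$. This is the datum from which the gauge trick of \cite{dhf} makes $(P\times P)/K$ a Riemannian groupoid. We will use it to extend $\iota$ to a neighborhood of $L$.

\subsection{The linear model}

Through $\iota$, the bundles $p^*\nu(L)$ and $p^*\g_L$ acquire flat connections. Let $V$ and $\g$ be their spaces of parallel sections. They are representations of $K$, and we give them invariant inner products. Since $P$ is simply connected,
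$$\nu(L)=P\times_KV,\qquad \g_L=P\times_K\g.$$
The letter $W$ will denote an open ball about $0\in V$, which we shrink when necessary. The {\bf linear model} is the action algebroid $(TP/K)\ltimes\nu(L)=(TP\times V)/K$, where $TP\times V$ is the tangent algebroid of the foliation by the copies $P\times\{v\}$.

\begin{definition}
A {\bf tube} is a smooth family of morphisms $\Phi_v:TP\to A$, $v\in W$, such that:
\begin{enumerate}[(a)]
\item $\Phi_0=\iota$ and $\Phi_{kv}(k\xi)=\Phi_v(\xi)$ for all $k\in K$;
\item the base map $\varphi:P\times W\to M$ descends to a tubular neighborhood, that is, an open embedding $P\times_KW\to M$ inducing the identity on $L$ and on $\nu(L)$.
\end{enumerate}
\end{definition}

Thus a tube is a morphism from the linear model to $A$, defined near $L$, written upstairs on $P\times W$.

\begin{remark}\label{rmk:tube}
Suppose that a family as in (a) is parametrized by a ball in some other representation $V'$, and that its base map descends to an open embedding. For an invariant vector field $\xi$ on $P$, the field $(\xi,0)$ descends to the anchor of a section of $A$ extending $\iota(\xi)$, and it commutes with the constant fields $(0,v')$. So the elements of $V'$ define parallel sections of $p^*\nu(L)$. Under the resulting isomorphism $V'\cong V$ the family is a tube.
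\end{remark}

\subsection{The morphism equation}

Use an arbitrary tubular neighborhood to identify an open set $U\supset L$ with $P\times_KW$, and let $q:U\to L$ be the projection. The fibered product
$$E=\{(\xi,a)\in TP\times A|_U:\ \d p(\xi)=\d q(\rho(a))\}$$
is a Lie algebroid over $P\times_LU=P\times W$, and its projections to $TP$ and $A$ are morphisms. The group $K$ acts on $E$ by automorphisms, through the first factor, and covers the diagonal action on $P\times W$.

An element of $E$ over $(x,0)$ can be written uniquely as $(\xi,\iota(\xi)+\eta(x))$ with $\eta\in\g$. This defines a $\g$-valued form $\eta$ of degree one on $E$, along $P\times\{0\}$. We extend it to $P\times W$ and average, so that it is $K$-equivariant. After shrinking $W$, it gives an equivariant isomorphism of vector bundles
$$E\cong TP\times W\times\g.$$
We call the tubular neighborhood and the extension $\eta$ the {\bf auxiliary data}.

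Let $y$ be the coordinate on $W$ and let $D$ be the differential of $\Omega(E)$. It restricts to $\d$ on the subalgebra $\Omega(P)$. Sorting terms by their degree in $\eta$, we write
\begin{align*}
Dy&=a(y,\eta)=a_0(y)+a_1(y)\eta,\\
D\eta&=b(y,\eta)=b_0(y)+b_1(y)\eta+b_2(y)(\eta,\eta),
\end{align*}
where the coefficients are vector-valued forms on $P$ depending smoothly on $y$. Since the anchor is tangent to $L$, we have $a_0(0)=0$ and $a_1(0)=0$. Since $\iota$ is a morphism, $b_0(0)=0$. Up to sign, $\partial_ya_0(0)$ and $b_1(0)$ are the connection forms of $p^*\nu(L)$ and $p^*\g_L$. They vanish because we trivialized these bundles by parallel sections. In summary,
\begin{equation}\label{eq:vanish}
a,\quad b,\quad \partial_ya,\quad \partial_\eta a,\quad \partial_\eta b\qquad\text{vanish at }(y,\eta)=(0,0).
\end{equation}

A bundle map $s:TP\to E$ that is a section of the projection is the same as a pair
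$$w=(F,u),\qquad F:P\to W,\quad u\in\Omega^1(P;\g),$$
with $s^*y=F$ and $s^*\eta=u$. Put $\NN(w)=(s^*a,s^*b)$. This depends on $w$ pointwise, with no derivatives. The {\bf defect} of $w$ is
$$(\alpha,\kappa)=\d w-\NN(w)\in\Omega^1(P;V)\oplus\Omega^2(P;\g).$$

\begin{lemma}\label{lem:bianchi}
The map $s$ is a morphism if and only if its defect vanishes. There is a constant $C$ such that every uniformly small $w$ satisfies, at each point of $P$,
$$|\d\alpha|\le C|w|\,(|\alpha|+|\kappa|),\qquad |\d\kappa|\le C|\alpha|+C|w|\,|\kappa|.$$
\end{lemma}

\begin{proof}
The operator $\delta=\d s^*-s^*D:\Omega(E)\to\Omega(P)$ is a graded derivation along $s^*$. It vanishes on $\Omega(P)$, and $\delta y=\alpha$, $\delta\eta=\kappa$. By the chain rule and the Leibniz rule,
$$\delta\psi=\sum_i\alpha^i\wedge s^*\frac{\partial\psi}{\partial y^i}+\sum_j\kappa^j\wedge s^*\frac{\partial\psi}{\partial\eta^j},\qquad\psi\in\Omega(E).$$
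This proves the first claim. Since $Da=D^2y=0$, we have $\d\alpha=-\d s^*a=-\delta a$, and in the same way $\d\kappa=-\delta b$. The estimates follow from the displayed formula and \eqref{eq:vanish}.
\end{proof}

\subsection{Existence of tubes}

The equation $\d w=\NN(w)$ has many solutions, since a morphism can be moved by inner automorphisms. The metric selects one solution for each normal vector.

\begin{theorem}\label{thm:tube}
Every frame admits a tube. Any two tubes of the same frame are joined, after shrinking $W$, by a smooth path of tubes.
\end{theorem}

\begin{proof}
Let $h$ be the Hodge homotopy operator of the metric on $P$ (Appendix \ref{app:hodge}). For $v\in V$, viewed as a constant function on $P$, consider the equation
\begin{equation}\label{eq:main}
w-h\NN(w)=(v,0).
\end{equation}

\emph{Solving the equation.} Fix an integer $m>\frac12\dim P$. The left side is a smooth map near the origin of the Sobolev space of pairs $w=(F,u)$ of class $H^m$. By \eqref{eq:vanish} it fixes the origin, and its derivative there is
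$$(F,u)\mapsto\big(F,\ u-h(\partial_yb_0(0)F)\big),$$
which is invertible. So for small $v$ there is exactly one solution $w_v=(F_v,u_v)$ in a fixed small ball. It depends smoothly on $v$, with $w_0=0$ and $F_v=v+O(|v|^2)$. If $v\mapsto w_v$ is smooth with values in $H^r$, for some $r\ge m$, then \eqref{eq:main} shows that it is smooth with values in $H^{r+1}$, on the same domain. Hence $w_v(x)$ is a smooth function of $(x,v)$.

\emph{The solution is a morphism.} The components of $\NN(w_v)$ have degrees $1$ and $2$. In these degrees $\d h+h\d$ is the identity, because $H^1(P;\R)=H^2(P;\R)=0$. The defect of $w_v$ therefore satisfies
$$(\alpha,\kappa)=\d h\NN(w_v)-\NN(w_v)=-h\,\d\NN(w_v)=(h\,\d\alpha,\,h\,\d\kappa).$$
Let $\epsilon=\sup|w_v|$. Since $h$ is bounded on $L^2$, Lemma \ref{lem:bianchi} gives, in $L^2$ norms and with $C'$ independent of $v$,
$$\|\alpha\|\le C'\epsilon\,(\|\alpha\|+\|\kappa\|),\qquad \|\kappa\|\le C'\|\alpha\|+C'\epsilon\,\|\kappa\|.$$
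For small $v$ the second inequality gives $\|\kappa\|\le2C'\|\alpha\|$, and the first then forces $\alpha=0$. So $\kappa=0$ as well, and $w_v$ defines a morphism $s_v:TP\to E$. Let $\Phi_v$ be its composition with the projection $E\to A$.

\emph{Descent.} The group $K$ acts by linear isometries on the Sobolev space. It commutes with $\NN$, and it commutes with $h$ because the metric is invariant. By uniqueness $w_{kv}=k\cdot w_v$, that is, $s_{kv}(k\xi)=k\,s_v(\xi)$. The projection $E\to A$ is $K$-invariant, so condition (a) holds. The base map descends to $[x,v]\mapsto[x,F_v(x)]$, which is the identity to first order along the compact submanifold $L$. It is therefore an open embedding for small $W$, and (b) holds.

\emph{Paths.} Every tube $\Phi$ arises from this construction for suitable auxiliary data. Indeed, take the tubular neighborhood defined by $\Phi$. Then $\xi\mapsto(\xi,\Phi_v(\xi))$ is an equivariant splitting of $E\to TP$, and we can choose the extension $\eta$ to vanish on its image. With these data $w=(v,0)$ is a morphism, so $\NN(w)=\d w=0$ and $w$ solves \eqref{eq:main}.

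Any two sets of auxiliary data are joined by a smooth path, since tubular neighborhoods are isotopic near $L$ and the extensions $\eta$ form an affine space. Solving \eqref{eq:main} with the additional parameter $t\in[0,1]$ gives a path of tubes. By compactness they are defined on a common ball.
\end{proof}

\section{Splitting of Lie algebroids}

Upstairs on $P\times W$, a tube is a flat connection. We now use it to write the algebroid as a product, and then we divide by $K$.

\subsection{The local model}

An {\bf inner action} of $K$ on a Lie algebroid $C$ is an action by automorphisms, together with an equivariant linear map $j:\kk\to\Gamma(C)$ such that $\exp(t\zeta)$ is the flow of $j(\zeta)$. This means that $\rho(j(\zeta))$ is the vector field generated by $\zeta$ on the base, and that the Lie derivative of sections along $\zeta$ is $[j(\zeta),\cdot\,]$.

Suppose that the action on the base is free. The sections $j(\zeta)$ span a subbundle of $C$ and commute with the invariant sections. So this subbundle descends to an ideal of $C/K$ on which the anchor vanishes. We denote the quotient Lie algebroid by $C/\!/K$.

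\begin{example}\label{ex:pullback}
Let $\varphi:N\to U$ be a principal $K$-bundle and $A$ a Lie algebroid over $U$. The action on $\varphi^!A$ is inner, with generators $(\zeta_N,0)$, and $\varphi^!A/\!/K=A$.
\end{example}

Given an inner action on $C\to W$, the diagonal action on $TP\times C$ is inner, with generators $(\zeta_P,j(\zeta))$. We call $(TP\times C)/\!/K$ the {\bf associated algebroid} over $P\times_KW$.

\subsection{The Splitting Theorem for Lie algebroids}

Together with Theorems \ref{thm:frames} and \ref{thm:tube}, the next result proves Theorem \ref{thmz:1}.

\begin{theorem}\label{thm:algebroid}
Let $\Phi$ be a tube with image $U\subset M$. There is an inner action of $K$ on the transverse algebroid $C\to W$, covering the linear action on $W$, such that $A|_U\cong(TP\times C)/\!/K$.
\end{theorem}

\begin{proof}
Let $N=P\times W$. The anchor followed by the first projection is a morphism $\varphi^!A\to TP$. Its kernel $\hat C$ restricts on each $\{x\}\times W$ to a transverse algebroid. The map
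$$\sigma:TP\times W\to\varphi^!A,\qquad\sigma(\xi,v)=((\xi,0),\Phi_v(\xi)),$$
is an equivariant morphism whose image is complementary to $\hat C$.

For a vector field $\xi$ on $P$ and $c\in\Gamma(\hat C)$, set $\nabla_\xi c=[\sigma(\xi),c]$. This is a connection on $\hat C$ along the submanifolds $P\times\{v\}$, and it is flat because $\sigma$ preserves brackets. As $P$ is simply connected, parallel transport identifies $\hat C$ with $P\times C$, where $C$ is the restriction to one slice $\{x_0\}\times W$. By the Jacobi identity the parallel sections are closed under the bracket. Their anchors commute with every $\xi$, so they do not depend on $x$. Hence $\varphi^!A=TP\times C$ as Lie algebroids.

The group $K$ preserves $\sigma$ and $\hat C$, so it preserves parallel sections and acts diagonally on the product. Define a section of $\hat C$ by
$$j(\zeta)=(\zeta_N,0)-\sigma(\zeta_P).$$
If $\xi$ is invariant, then $\sigma(\xi)$ commutes with both terms. Invariant fields span $TP$, so $j(\zeta)$ is parallel, that is, a section of $C$. For parallel $c$ we have $[j(\zeta),c]=[(\zeta_N,0),c]$, which is the Lie derivative of $c$ along $\zeta$. The anchor of $j(\zeta)$ is $\zeta_W$, and $j$ is equivariant. So the action on $C$ is inner, and the generator $(\zeta_N,0)$ corresponds to $(\zeta_P,j(\zeta))$. Example \ref{ex:pullback} finishes the proof.
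\end{proof}

For groupoids, we obtain the part of the linearization theorem that survives without properness.

\begin{corollary}
Let $G\toto M$ be a Lie groupoid and $L$ a compact leaf of its algebroid, with $\pi_1(L)$ finite. There is a morphism from a proper linear groupoid $(P\times P\times W)/K$ to $G$ that covers a tubular neighborhood of $L$. The pullback of $G$ to $P\times W$ is the product of the pair groupoid of $P$ and the restriction of $G$ to a slice.
\end{corollary}

\begin{proof}
The groupoid $P\times P\times W\toto P\times W$ has simply connected source fibers. So a tube integrates to a unique morphism $\Psi$ from it to $G$ \cite{mm}, and $\Psi$ is $K$-invariant by uniqueness. The product decomposition sends an arrow $g$ from $\varphi(x',v')$ to $\varphi(x,v)$ to $\big(x,x',\Psi(x_0,x,v)\,g\,\Psi(x',x_0,v')\big)$.
\end{proof}

\begin{remark}
Suppose that $L$ is simply connected and that the anchor of $C$ vanishes to second order at $0$. Then $K$ is connected and acts trivially on $W$, so the singular foliation of $A$ is a product near $L$. The formal version of this statement is proved in \cite{lgr}, and it also covers noncompact leaves and foliations that do not come from an algebroid. We do not treat those cases.
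\end{remark}

\section{Splitting of Poisson structures}

We apply Theorem \ref{thm:tube} to the cotangent algebroid. It is convenient to identify a Poisson structure with its graph and to work with Dirac structures. Our conventions are in Appendix \ref{app:dirac}.

\subsection{The coupling model}\label{sub:coupling}

A {\bf Hamiltonian germ} is the germ, at a fixed point $0$, of a $K$-manifold $W$ with an invariant Poisson structure $\pi_W$ and an equivariant map $\mu:W\to\kk^*$, such that
$$\pi_W(0)=0,\qquad\mu(0)=0,\qquad\zeta_W=\pi_W^\sharp(\d\mu^\zeta),\quad\text{where }\mu^\zeta=\<\mu,\zeta\>.$$
By Bochner's theorem we may take $W$ to be a ball in a representation. Let $\E$ be the graph of $\pi_W$.

Let $\omega$ be a closed $2$-form on $L$, and fix a connection form $\theta$ on $P$. On $P\times W$ consider the invariant Dirac structure
$$e^\Omega(TP\times\E),\qquad\Omega=p^*\omega+\d\<\mu,\theta\>.$$
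The contraction of $\Omega$ with $\zeta_P+\zeta_W$ is $-\d\mu^\zeta$. So this Dirac structure contains the tangent spaces to the orbits, and it is the pullback of a Dirac structure $\D_0$ on $P\times_KW$. This is the {\bf minimal coupling} \cite{bf,stern,vor1}. It has $(L,\omega)$ as a leaf, and it induces $\pi_W$ on the fibers. If $\omega$ is symplectic, it is a Poisson structure near $L$.

The map $\xi\mapsto\xi+i_\xi\Omega$ induces an invariant morphism $TP\times W\to\D_0$. Its restriction to $v=0$ is the {\bf tautological frame} $\iota_0$. By Remark \ref{rmk:tube} the morphism itself is a tube for $\iota_0$, the {\bf tautological tube}.

\subsection{Potentials}

Let $(L,\omega)$ be a compact leaf of a Dirac structure $\D$ on $M$, with a frame $(P,\iota)$. Let $\Phi$ be either a tube, or a smooth family of tubes with parameter $t\in\R$. To treat both cases together, put
$$(Y,Y_0)=(W,\{0\})\qquad\text{or}\qquad(Y,Y_0)=(W\times\R,\{0\}\times\R).$$
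Let $N=P\times Y$. The base map $\varphi:N\to M$ is an invariant submersion, and it equals $p$ on $P\times Y_0$. As in the proof of Theorem \ref{thm:algebroid}, $\Phi$ defines an equivariant morphism
$$\sigma:TP\times Y\to\varphi^!\D,\qquad\sigma(\xi)=\xi+\beta(\xi).$$
Here $\beta(\xi)\in T^*N$ is the pullback of the covector part of $\Phi(\xi)$.

\begin{definition}
A {\bf potential} for $\Phi$ is an invariant $1$-form $\gamma$ on $N$ that pulls back to zero on $P\times Y_0$ and satisfies $i_\xi(p^*\omega+\d\gamma)=\beta(\xi)$ for all $\xi\in TP\times Y$.
\end{definition}

For example, $\<\mu,\theta\>$ is a potential for the tautological tube.

\begin{lemma}\label{lem:potential}
Potentials exist.
\end{lemma}

\begin{proof}
Since the image of $\sigma$ is isotropic, there is a $2$-form $B_0$ on $N$ with $i_\xi B_0=\beta(\xi)$. For vector fields $\xi,\xi'$ along $P$, Cartan's formulas give
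$$\beta([\xi,\xi'])=\mathcal L_\xi\beta(\xi')-i_{\xi'}\d\beta(\xi)-i_{\xi'}i_\xi\d B_0.$$
Since $\sigma$ preserves brackets, the last term vanishes. So in the bigrading of forms on $P\times Y$, the form $\d B_0$ has components only in bidegrees $(1,2)$ and $(0,3)$. By $\d^2B_0=0$ the first component is closed along $P$. As $P$ is simply connected, it is the differential along $P$ of a form $B_1$ of bidegree $(0,2)$. Then $\d(B_0-B_1)$ is closed and of bidegree $(0,3)$. It is thus pulled back from $Y$, where it has a primitive $B_2$. The form $B=B_0-B_1-B_2$ is closed and satisfies $i_\xi B=\beta(\xi)$. Both properties survive averaging, so we may take $B$ invariant.

Since $H^2(N;\R)=0$, we can write $B=p^*\omega+\d\gamma$ with $\gamma$ invariant. If $X$ is tangent to $P\times Y_0$, the definition of $\omega$ gives $B(\xi,X)=\beta(\xi)(X)=p^*\omega(\xi,X)$. Because $\dim Y_0\le1$, the forms $B$ and $p^*\omega$ have the same pullback to $P\times Y_0$. Hence the pullback $\gamma_0$ of $\gamma$ to $P\times Y_0$ is closed. Subtracting from $\gamma$ the pullback of $\gamma_0$ under the projection $N\to P\times Y_0$, we obtain a potential.
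\end{proof}

\begin{proposition}\label{prop:transverse}
Let $\gamma$ be a potential. Then:
\begin{enumerate}[(i)]
\item There is an invariant Dirac structure $\E$ on $Y$ such that
$$\varphi^!\D=e^{p^*\omega+\d\gamma}(TP\times\E).$$
Along $Y_0$ it is the sum of $TY_0$ and its annihilator.
\item The functions $\mu^\zeta=\gamma(\zeta_N)$ define an equivariant map $\mu:Y\to\kk^*$ that vanishes on $Y_0$, and $\zeta_Y+\d\mu^\zeta$ is a section of $\E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B=p^*\omega+\d\gamma$. The invariant Dirac structure $e^{-B}\varphi^!\D$ contains $TP\times Y$. Since $P$ is connected, it equals $TP\times\E$ for an invariant Dirac structure $\E$ on $Y$. Along $P\times Y_0$ its projection to $TN$ is $(\d\varphi)^{-1}(TL)=T(P\times Y_0)$. So $\E$ projects onto $TY_0$ there, and (i) follows because $Y_0$ carries no nonzero $2$-form.

The field $\zeta_N$ lies in $\ker\d\varphi\subset\varphi^!\D$, and invariance of $\gamma$ gives $i_{\zeta_N}B=-\d\mu^\zeta$. Hence $\zeta_N+\d\mu^\zeta$ lies in $TP\times\E$. This says that $\mu^\zeta$ is constant along $P$ and that $\zeta_Y+\d\mu^\zeta\in\E$. The map $\mu$ is equivariant because $\gamma$ is invariant. It vanishes on $Y_0$ because $\zeta_N$ is tangent to $P\times Y_0$.
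\end{proof}

When $Y=W$, part (i) says that $\E_0=T_0^*W$. So near $0$ the structure $\E$ is the graph of a Poisson structure $\pi_W$ vanishing at $0$. A tube and a potential therefore determine a Hamiltonian germ.

\subsection{The Splitting Theorem for Poisson structures}

In view of Theorem \ref{thm:frames}, the following statement contains Theorem \ref{thmz:2}.

\begin{theorem}\label{thm:poisson}
Let $(L,\omega)$ be a compact leaf of a Dirac structure $\D$, with a frame $(P,\iota)$. Choose a tube and a potential, and let $\D_0$ be the minimal coupling of the resulting Hamiltonian germ.
\begin{enumerate}[(i)]
\item In the tubular neighborhood defined by the tube, $\D=e^{\d\lambda}\D_0$ for a $1$-form $\lambda$ that vanishes at the points of $L$.
\item If $\D$ is Poisson, there is a Poisson diffeomorphism from $\D_0$ to $\D$, defined near $L$, that fixes $L$ pointwise and takes $\iota_0$ to $\iota$.
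\end{enumerate}
\end{theorem}

\begin{proof}
The form $\gamma-\<\mu,\theta\>$ is invariant and vanishes on the fields $\zeta_N$. So it equals $\varphi^*\lambda$ for a $1$-form $\lambda$ on $P\times_KW$. By Proposition \ref{prop:transverse}, the structures $\D$ and $e^{\d\lambda}\D_0$ have the same pullback to $N$, so they are equal. Moreover $e^{\d\lambda}$ takes the tautological tube to $\Phi$, because $i_\xi(\Omega+\varphi^*\d\lambda)=\beta(\xi)$. The pullback of $\lambda$ to $L$ is zero, so there is a function $f$ with $\d f=\lambda$ at the points of $L$. Replacing $\lambda$ by $\lambda-\d f$ proves (i).

For (ii) we use Moser's argument, as in \cite{am}. Put $g_t=e^{t\,\d\lambda}$ and $\D_t=g_t\D_0$ for $t\in[0,1]$. Each $\D_t$ has $(L,\omega)$ as a leaf, so all of them are Poisson on a common neighborhood of $L$. There is then a unique vector field $X_t$ with $X_t-\lambda\in\D_t$. It vanishes on $L$, so its flow $\psi_t$ exists near $L$ up to time $1$ and fixes $L$. For a local section $e$ of $\D_0$,
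$$\frac{\d}{\d t}\,\psi_t^*(g_te)=\psi_t^*\big(\mathcal L_{X_t}(g_te)+i_{\rho(e)}\d\lambda\big)=\psi_t^*[X_t-\lambda,\,g_te].$$
The sections $\psi_t^*(g_te)$ span $\psi_t^*\D_t$, and the right side lies in $\psi_t^*\D_t$. So this subbundle does not depend on $t$, and $\psi_1^*\D=\D_0$. The section $X_t-\lambda$ of $\D_t$ vanishes along the leaf $L$, and hence so does its bracket with any other section. Therefore $\psi_1^*(g_1e)=e$ along $L$, and $\psi_1$ takes $\iota_0$ to $g_1\iota_0=\iota$.
\end{proof}

We now show that the Hamiltonian germ does not depend on the choices.

\begin{theorem}\label{thm:unique}
The Hamiltonian germs obtained from two tubes of the same frame, with any potentials, are isomorphic.
\end{theorem}

\begin{proof}
Call the given data $(\Phi^0,\gamma^0)$ and $(\Phi^1,\gamma^1)$. By Theorem \ref{thm:tube} the tubes belong to a smooth family, which we may take to be constant for $t\le0$ and for $t\ge1$. Let $\gamma$ be a potential for the family.

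We first arrange that $\gamma$ restricts to $\gamma^0$ and $\gamma^1$. The difference $\gamma'=\gamma^0-\gamma|_{t=0}$ satisfies $i_\xi\d\gamma'=0$, so $\d\gamma'$ is pulled back from $W$. Since $W$ is a ball and $P$ is simply connected, $\gamma'=\lambda+\d f$ for an invariant $1$-form $\lambda$ on $W$ and an invariant function $f$ on $P\times W$. The function $f$ is constant on $P\times\{0\}$, and we take it to be zero there. Adding $(1-t)\lambda+\d((1-t)f)$ to $\gamma$ gives another potential. It restricts to $\gamma^0$ at $t=0$, and its restriction to $t=1$ is unchanged. We correct the other end in the same way.

Let $\E$ and $\mu$ be given on $W\times\R$ by Proposition \ref{prop:transverse}. Their pullbacks to $t=0$ and $t=1$ are the two germs. Along $\{0\}\times\R$ we have $\E=\R\partial_t\oplus T^*W$, so near $\{0\}\times[0,1]$ the bundle $\E$ is a graph over $\R\partial_t\oplus T^*W$. It thus has a unique section of the form $\partial_t+X+c\,\d t$ with $X$ tangent to $W$, and $c=0$ because $\E$ is isotropic.

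The vector field $\partial_t+X$ lies in $\E$, so its flow preserves $\E$. It is invariant by uniqueness, and $X$ vanishes on $\{0\}\times\R$. Pairing it with the section $\zeta_W+\d\mu^\zeta$ of $\E$ shows that it annihilates $\mu^\zeta$. Its time-one flow is the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmz:3}]
Isomorphic Hamiltonian germs have isomorphic couplings, compatibly with the tautological frames. The induced map on isomorphism classes is onto by Theorem \ref{thm:poisson}. Suppose that two couplings are isomorphic in the sense of (b). The isomorphism turns their tautological tubes into two tubes of the same frame. With the potentials $\<\mu,\theta\>$, these tubes determine the two original germs, which are therefore isomorphic by Theorem \ref{thm:unique}.
\end{proof}

\subsection{Some special cases}

Along $P\times\{0\}$ we have $\zeta_N=\zeta_P$, so the identity $\d\mu^\zeta=-i_{\zeta_N}B$ gives
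\begin{equation}\label{eq:dmu}
\d_0\mu^\zeta=-\iota(\zeta_P)\in\g=V^*.
\end{equation}
The earlier normal forms follow from this formula.

\begin{corollary}[Conn \cite{conn}, Crainic--M\u arcu\c t \cite{cm}]
Let $L$ be a symplectic leaf with $T^*M|_L\cong TP/K$, where $P$ is compact and simply connected and $H^2(P;\R)=0$. Near $L$, the Poisson structure is isomorphic to its first order model, the minimal coupling on $P\times_K\kk^*$.
\end{corollary}

\begin{proof}
Use the given isomorphism as a frame. By \eqref{eq:dmu} the map $\mu$ is a local diffeomorphism at $0$. Being an equivariant moment map, it identifies $\pi_W$ with the linear Poisson structure on $\kk^*$.
\end{proof}

\begin{corollary}[Monnier--Zung \cite{mz}]
Let $\kk$ be a compact semisimple subalgebra of the isotropy algebra at a zero of a Poisson structure. There are local coordinates $(x_i,y_j)$, with the $\d x_i$ spanning $\kk$ at the origin, in which all brackets $\{x_i,x_{i'}\}$ and $\{x_i,y_j\}$ are linear.
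\end{corollary}

\begin{proof}
Use the frame of Example \ref{ex:point}. By \eqref{eq:dmu} the map $\mu$ is a submersion at $0$. Take $x=\mu$, and let $y$ be an equivariant linear projection onto $\ker\d_0\mu$. In this chart $K$ acts linearly, and the Hamiltonian vector fields of the $x_i$ generate the action.
\end{proof}

The next statement lies at the opposite extreme. It applies, for instance, to every transverse structure that vanishes to second order.

\begin{corollary}
Let $(L,\omega)$ be a compact simply connected symplectic leaf with nilpotent isotropy Lie algebra. There are closed $2$-forms $\omega_i$ on $L$ and Casimir functions $f_i$ of the transverse structure $(W,\pi_W)$, vanishing at $0$, with the following property. A neighborhood of $L$ is isomorphic to $L\times W$, with symplectic leaves
$$\Big(L\times O,\ \ \omega+\sum_if_i(O)\,\omega_i+\omega_O\Big),$$
where $(O,\omega_O)$ runs over the leaves of $W$. In particular, if every Casimir germ of $\pi_W$ at $0$ is constant, the Poisson structure is a product near $L$.
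\end{corollary}

\begin{proof}
The group $K$ is connected, since $\pi_0(K)\cong\pi_1(L)$. The linear vector field $\zeta_W$ is Hamiltonian, so it is a coadjoint operator of the isotropy algebra, and hence nilpotent. It is also skew-symmetric, so it is zero. Thus $K$ acts trivially on $W$. It follows that $\mu=\sum_if_i\epsilon_i$, where the $f_i$ are Casimirs and the $\epsilon_i$ form a basis of $(\kk^*)^K$. Each $\d\<\epsilon_i,\theta\>$ is the pullback of a closed form $\omega_i$ on $L$. The restriction of $\Omega$ to $P\times O$ is then the pullback of $\omega+\sum_if_i(O)\omega_i$.
\end{proof}

\begin{example}
Consider $S^2\times\R$ with symplectic leaves $(S^2\times\{y\},(1+y^2)\omega)$. It is not linearizable around $y=0$, since the leaves of its first order model all have the same area. Its normal form has $P=S^3$ and $K=S^1$, with $K$ acting trivially on $\R$ and $\mu$ a multiple of $y^2$. Here $\iota$ vanishes on $\kk$. This shows why frames must be allowed to have a kernel.
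\end{example}

\begin{example}
The hypothesis on $\pi_1(L)$ cannot be dropped. Over a symplectic $2$-torus, take a flat line bundle whose holonomy group is generated by $y\mapsto y/2$, and lift the symplectic form to the horizontal leaves. The transverse Poisson structure along the zero section vanishes. In a minimal coupling with $\pi_W=0$ the identity component of $K$ acts trivially on $W$, so the leaf has finite holonomy. Hence this Poisson structure is not a minimal coupling with compact structure group.
\end{example}

\appendix

\section{Standard tools}

We collect the facts from analysis and from Dirac geometry that were used above.

\subsection{The Hodge homotopy operator}\label{app:hodge}

Let $P$ be a compact Riemannian manifold, and let $\mathbf G$ be the Green operator of its Hodge Laplacian. The operator $h=\d^*\mathbf G$ lowers the degree of a form by one, and we let it act componentwise on vector-valued forms. It has the following properties:
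\begin{enumerate}[(i)]
\item $\d h+h\d$ is the identity minus the projection onto harmonic forms;
\item $h$ is bounded from the Sobolev space $H^r$ to $H^{r+1}$, for every $r\ge0$;
\item $h$ commutes with isometries.
\end{enumerate}
We also use that a smooth fiber-preserving map, from an open subset of a vector bundle over $P$ to another vector bundle over $P$, induces a smooth map on sections of class $H^r$ whenever $r>\frac12\dim P$.

\subsection{Dirac structures}\label{app:dirac}

For this material see \cite{blm,cfm}. A {\bf Dirac structure} is a subbundle $\D\subset TM\oplus T^*M$ that is maximal isotropic for the natural symmetric pairing and whose sections are closed under the bracket
$$[X+\alpha,X'+\alpha']=[X,X']+\mathcal L_X\alpha'-i_{X'}\d\alpha.$$
It is a Lie algebroid. Each leaf carries the closed form defined by $\omega(X,X')=\alpha(X')$ for $X+\alpha\in\D$. The graph $\{\pi^\sharp\alpha+\alpha\}$ of a Poisson structure is a Dirac structure isomorphic to the cotangent algebroid. A Dirac structure is such a graph on the open set where the leafwise forms are nondegenerate. Moreover:
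\begin{enumerate}[(i)]
\item For a closed $2$-form $B$, the {\bf gauge transformation} $e^B(X+\alpha)=X+\alpha+i_XB$ preserves the pairing and the bracket.
\item If $f:N\to M$ is transverse to the leaves, then $f^!\D=\{X+f^*\alpha:\d f(X)+\alpha\in\D\}$ is a Dirac structure, canonically isomorphic to the pullback algebroid. Pullback is functorial, and $f^!e^B\D=e^{f^*B}f^!\D$.
\item Let $f$ be a surjective submersion. A Dirac structure on $N$ that contains $\ker\d f$ is the pullback of a unique Dirac structure on $M$, provided that $f$ has connected fibers, or that $f$ is a principal bundle and the structure is invariant.
\item The flow of a vector field contained in $\D$ preserves $\D$.
\end{enumerate}

\end{document}
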